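\documentclass[12pt, letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{atheo}{Theorem}
\renewcommand{\theatheo}{\Alph{atheo}}
\newtheorem{lem}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{defin}{Definition}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\df}{\operatorname{def}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\HS}{\mathrm{HS}}

\begin{document}
\title{Weak mixing of generic steady incompressible flows and Hamiltonian systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a $C^1$-generic steady incompressible flow on a closed connected manifold of dimension $N\geq3$ is weakly mixing. In particular, all its measurable first integrals are constant. We also prove that a $C^2$-generic Hamiltonian with two or more degrees of freedom is weakly mixing on each component of almost every energy level. This settles the generic ergodic hypothesis in these two classes, including three dimensional flows and two degrees of freedom, where the invariant tori of smooth systems separate the phase space. Both results come from one theorem on random perturbations of a return map which is only assumed to be measurable. Its proof rests on the size of the contact set between the regions where an approximate first integral takes different values.
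\end{abstract}

\noindent\textbf{AMS subject classifications.} 37A25, 37C10, 37C20, 37J40, 76F25.

\medskip
\noindent\textbf{Keywords.} First integrals, incompressible flows, ergodic hypothesis, weak mixing, generic Hamiltonians.

\section{Introduction}

The goal of this paper is to determine the first integrals of a typical conservative flow. A first integral of an incompressible field $X$ is a solution of
$$X\cdot\nabla w=0.$$
Such functions obstruct equidistribution in statistical mechanics, and they govern diffusion and front propagation under strong stirring. The ergodic hypothesis asserts that in general there are none, apart from those imposed by the conservation of energy.

The validity of this hypothesis depends on regularity. Oxtoby and Ulam \cite{OU} proved that a generic volume-preserving homeomorphism is ergodic. Markus and Meyer \cite{MM} deduced from KAM theory that a generic $C^\infty$ Hamiltonian is not. We treat vector fields of class $C^1$, the classical setting in which streamlines are uniquely defined.

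\subsection{The conservative framework}

In the first of our two settings, $M$ is a closed connected manifold of dimension $N$ with a smooth volume form, and $\mathfrak X^1(M)$ is the Banach space of divergence-free $C^1$ fields. In the second, $M$ is a closed symplectic manifold and $H\in C^2(M)$. Each regular level of $H$ then carries the Liouville measure, which the Hamiltonian flow preserves. A property is \emph{generic} if it holds on a dense $G_\delta$ set.

\begin{defin}[First integrals and eigenfunctions]
Let a flow $\Phi_t$ preserve a finite measure. A function $w\in L^2$ is an eigenfunction of frequency $\lambda\in\R$ if $w\circ\Phi_t=e^{i\lambda t}w$ for all $t$. It is a first integral if $\lambda=0$. The flow is \emph{ergodic} if all first integrals are constant, and \emph{weakly mixing} if all eigenfunctions are constant.
\end{defin}

\subsection{A short review of related results}

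First integrals are studied in the work of El Smaily and Kirsch \cite{EK} on the speed-up of KPP fronts. They showed that an $H^1$ first integral is constant on each ergodic component. They also showed that the contact between two components decides whether the two constants can differ. For tangent balls the constants must agree in dimensions two and three, and need not agree in higher dimensions. Lemma \ref{contact} below is a loose analogue for approximate first integrals, which are regular only at one very small scale.

Eigenfunctions play the same role for diffusion. A field $X$ is \emph{relaxation enhancing} if, for every $t>0$ and every initial datum in $L^2$, the solution of $u_t+BX\cdot\nabla u=\Delta u$ at time $t$ tends in $L^2$ to its average as $B\to\infty$.

\begin{atheo}[Constantin, Kiselev, Ryzhik and Zlato\v s \cite{CKRZ}]\label{ckrz}
A Lipschitz incompressible field on a closed Riemannian manifold is relaxation enhancing if and only if it has no nonconstant eigenfunction in $H^1$.
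\end{atheo}

Ergodic incompressible flows exist on all closed connected manifolds of dimension $N\geq3$ \cite{HPT}. For generic flows, topological mixing was proved by Bessa \cite{Bessa}, and a Hamiltonian version is in \cite{BFRV}. In discrete time, Avila, Crovisier and Wilkinson \cite{ACW} proved that $C^1$-generic conservative maps of positive entropy are weakly mixing. For ergodicity, the entropy assumption was removed very recently.

\begin{atheo}[Tang and Li \cite{TL}]\label{tl}
A $C^1$-generic volume-preserving diffeomorphism of a closed connected manifold of dimension at least two is ergodic.
\end{atheo}

\subsection{The question for steady flows}

Theorem \ref{tl} leaves three difficulties. First, a flow need not have a closed cross section. Its return map to a union of discs is discontinuous, and it has unbounded derivatives when there are stagnation points. The proof in \cite{TL} starts from a smooth map of a closed manifold, and in dimension two it uses the directions contracted by the derivative. Second, a Hamiltonian has a continuum of return maps, and one perturbation must serve almost all of them. Third, eigenfunctions of a flow involve the return time as well as the return map.

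\section{Main results: first integrals and eigenfunctions of generic flows}

The proofs of all statements in this section are given in Section \ref{proofs}.

\begin{thm}\label{flows}
If $N\geq3$, the flow of a generic $X\in\mathfrak X^1(M)$ is weakly mixing.
\end{thm}

By Theorem \ref{ckrz}, a generic steady incompressible flow is therefore relaxation enhancing. Theorem \ref{flows} also holds among periodic flows of zero average (Appendix \ref{appB}).

\begin{thm}\label{ham}
Let $M$ be a closed symplectic manifold of dimension at least four. For a generic $H\in C^2(M)$, Lebesgue almost every $e\in H(M)$ is a regular value, and the flow on each connected component of $H^{-1}(e)$ is weakly mixing.
\end{thm}

\begin{rem}
Neither dimension can be lowered, since a nondegenerate centre on a surface is persistently surrounded by closed streamlines. We make no claim for manifolds with boundary, or for restricted classes such as kinetic plus potential Hamiltonians.
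\end{rem}

\subsection{Random perturbations of a measurable return map}\label{setup}

Let $d\geq2$, and let $\Sigma\subset\R^d$ be a finite union of open cubes with disjoint closures. Shrinking each cube about its centre by the factors $1/2$, $2/3$ and $3/4$ gives sets $\Sigma'\subset\Sigma''\subset\Sigma'''$. The cubes of $\Sigma'$ are the \emph{cores}. We write $|\cdot|$ for Lebesgue measure and $\av$ for an average.

\begin{defin}[Admissible pairs]\label{adm}
Let $R$ be an invertible measure-preserving map of a full measure subset of $\Sigma$, and let $\tau\in L^1(\Sigma)$ be real. The pair $(R,\tau)$ is admissible if there are $q\in\mathbb N$ and $\eps_0>0$ such that every sequence $x_0,\dots,x_{q-1}$ with $x_{t+1}=R(y_t)$ and $|y_t-x_t|\leq\eps_0$ has a term in $\Sigma'$.
\end{defin}

We take $\eps_0$ and a dyadic number $s_0$ smaller than $1/100$ of the side of each cube. For a large integer $K$, put
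$$\delta=K^{-4},\qquad n=K^{11},\qquad r=2^{-\lceil K^{1/3}\rceil},\qquad\rho=2^{-K}.$$
Constants $c,C>0$ do not depend on $K$. \emph{The letter $L$ stands for a quantity of the form $K^C$, and $A$ for one of the form $\exp(C\log^2K)$.} They may change from line to line, and both are $r^{-o(1)}$.

For each dyadic $s\leq s_0$, choose a maximal $s$-separated set of \emph{centres} in $\Sigma'''$. The \emph{kick} of scale $s$, centre $a$ and parameter $\xi$, with $|\xi|\leq1$, is the time-one map of a smooth divergence-free field $V$ such that
$$\operatorname{supp}V\subset B(a,3s),\quad V=\delta s\xi\ \text{ on }B(a,5s/2),\quad|V|+s|\nabla V|\leq C\delta s.$$
One obtains $V$ by cutting off a linear potential of the constant field. For even $d$ one can cut off a linear Hamiltonian. On $B(a,2s)$ the kick is the translation by $\delta s\xi$. We divide the kicks of each scale into $C$ \emph{layers}, each with disjoint supports, and compose them layer by layer.

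We define three random maps. All choices are independent, and each $\xi$ is uniform in the unit ball.
\begin{itemize}
\item $\pi$ is the composition of all kicks of all scales in $[\rho^3,s_0]$, one scale after another.
\item $\eta$ consists of new kicks of scale $\rho$, each switched on with probability $1/2$.
\item $\kappa$ acts at the \emph{sites}, which are the centres $a_i$ of scale $r$ with $B(a_i,4r)\subset\Sigma'$. Each site is \emph{active} with probability $r^{1/2}$. An active site applies a measure-preserving diffeomorphism, $C\delta$-close to the identity in $C^1$, and adds a time delay bounded by $1$. Both are supported in $C_i=B(a_i,3r)$. On $B(a_i,2r)$ the map is the translation by $\delta r\xi$ and the delay is $r^3\zeta$, where $\zeta$ is uniform in $[0,1]$. Elsewhere they may depend on $(\xi,\zeta)$ in any measurable way. We denote the total delay of $\kappa$ by $\vartheta$.
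\end{itemize}
The perturbed pair is
$$g=R\pi\kappa\eta,\qquad\tau_g=\tau\circ\pi\kappa\eta+\vartheta\circ\eta.$$
Let $\Pi_\lambda$ be the orthogonal projection of $L^2(\Sigma)$ onto $\{w:\ w\circ g=e^{i\lambda\tau_g}w\}$.

\begin{thm}\label{main}
Let $(R,\tau)$ be admissible, and let $\phi\in L^2$ be supported in one core. As $K\to\infty$, the following limits hold in probability.
\begin{enumerate}
\item[(a)] If $\int\phi=0$, then $\|\Pi_0\phi\|_2\to0$.
\item[(b)] If $J\subset\R\setminus\{0\}$ is compact, then $\sup_{\lambda\in J}\|\Pi_\lambda\phi\|_2\to0$.
\end{enumerate}
\end{thm}

The law of the perturbation does not depend on $R$. This is what allows us to treat many energy levels at once.

\subsection{Contact sets and approximate first integrals}

The proof of Theorem \ref{main} relies on three lemmas.

\begin{lem}[Close returns]\label{returns}
Fix $\kappa$ and $\eta$, possibly equal to the identity. For $m\geq1$ and $\eps\geq\rho^3$,
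$$\E\,|\{x:\ |g^mx-x|\leq\eps\}|\leq(Km)^{C\log(2m)}\eps^d.$$
\end{lem}

Let $g_0=R\pi$, and let $\hat g$ be its first return map to $\Sigma'$. The return time is at most $q$. Divide each core into equal cubes, called \emph{cells}, of diameter between $\delta\rho/2$ and $\delta\rho$. Let $B_x$ be the cell of $x$, and let $\mathsf M$ be the operator of averaging over cells. On $L^2(\Sigma')$ put
$$QF=\mathsf M\big((\mathsf MF)\circ\hat g^{\,n}\big).$$

\begin{lem}[Few approximate components]\label{hs}
The Hilbert--Schmidt norm of $Q$ satisfies $\E\|Q\|_{\HS}^2\leq A$.
\end{lem}

For a frequency $\nu\in\R$, define unitary operators and a defect by
$$U_0F=e^{-i\nu\tau\circ\pi}F\circ g_0,\qquad U_1F=e^{-i\nu\vartheta}(U_0F)\circ\kappa,$$
$$\df_\nu(v)=\|U_1v-v\|_{L^1(\Sigma)}+\int_{\Sigma'}\av_{y\in B_x}|v(x)-v(y)|\,dx.$$

\begin{lem}[Components in contact]\label{contact}
Fix $\eps\in(0,1/2)$. Let $\Lambda\subset\{0\}\cup[2r^{-3},3r^{-3}]$ be a deterministic set with at most $r^{-C}$ elements. With probability tending to one, $(\pi,\kappa)$ has the following property. Suppose that $\nu\in\Lambda$, that $|v|$ takes only the values $0$ and $1$, and that $\df_\nu(v)\leq r^{2d}$. Then, in each core, the proportion occupied by $\{v\neq0\}$ is less than $\eps$ if $\nu\neq0$, and lies outside $[\eps,1-\eps]$ if $\nu=0$.
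\end{lem}

\subsection{A comparison with the case of diffeomorphisms}

Random kicks at many scales, close return estimates, a second moment bound for nearby orbits, and the replacement of a fine scale by a Markov chain all appear in \cite{TL}. Varying a parameter seen by only one point of an orbit is an older device, used for example by Kaloshin and Hunt \cite{KH}.

The new points are the following. Lemma \ref{hs} treats one orbit as an obstacle for another, and removes it by a Hardy inequality and Nash's method \cite{Nash}, with no continuity of $R$. Lemma \ref{contact} uses that the contact set between two parts of a cube meets at least $cr^{1-d}$ sites, whereas there are only $e^A$ relevant ways to divide the cube. This argument is the same for $d=2$ as for larger $d$. Finally, the random delays remove the nonzero frequencies.

\section{Proofs}\label{proofs}

We begin with two observations. The map $\pi\kappa\eta$ has at most $CK$ layers. Hence every composition of consecutive layers is $2$-bi-Lipschitz, and it moves points by at most $C\delta$. We say that $x$ \emph{uses} a kick if its image under the preceding layers lies in $B(a,3s)$. We say that $x$ is \emph{centred} at the kick if this image lies in $B(a,3s/2)$.

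\begin{itemize}
\item[(F1)] A point uses at most $C$ kicks of each scale. Two points using the same kick of scale $s$ are within $12s$ of each other. Each point of $\Sigma''$ is centred at a kick of $\pi$ of each scale.
\item[(F2)] Freeze some parameters and call the others free. Consider the Markov chain in which the free parameters are drawn afresh at each step. It can be coupled with the true orbit so that the two agree until a free kick is used at two different steps.
\end{itemize}
To see (F2), note that changing an unused parameter changes neither an orbit segment nor the list of kicks it uses. So, given this list and its parameters, the remaining parameters are still independent with their original laws.

\subsubsection*{Proof of Lemma \ref{returns}}

Let $\Pp$ be the product of Lebesgue measure in $x_0$ and the law of $\pi$. Put $x_t=g^tx_0$; this sequence is stationary under $\Pp$. Let $\Gamma(m)$ be the least constant such that
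$$\Pp(|x_j-x_0|\leq\eps)\leq\Gamma(m)\eps^d\quad\text{for }1\leq j\leq m\text{ and }\eps\geq\rho^3,$$
and set $\Gamma(0)=0$. With $m^-=\min(m-1,\lfloor m/2\rfloor+q)$, we claim that
\begin{equation}\label{rec}
\Gamma(m)\leq CK\delta^{-d}m^2\big(1+\Gamma(m^-)\big).
\end{equation}
The lemma follows after $C\log(2m)$ iterations.

We may assume $\eps\leq\eps_0/2$. Suppose $|x_m-x_0|\leq\eps$. There is then $t\in[0,m-1]$ such that $x_t\in\Sigma''$ and $|t-j|\leq m^-$ for all $0\leq j<m$. For $m>2q$, apply Definition \ref{adm} to the $q$ terms starting at time $\lfloor m/2\rfloor$. For $m\leq2q$, apply it to the periodic repetition of $x_1,\dots,x_m$, and take $t=0$ if the term found is $x_m$.

Let $h$ be the distance from $x_t$ to the nearest $x_j$ with $0\leq j<m$ and $j\neq t$; set $h=\infty$ if $m=1$. The case $h\leq26\eps$ contributes at most $Cm^2\Gamma(m^-)\eps^d$. Otherwise let $s$ be the largest scale of $\pi$ with $13s\leq h$. The point $x_t$ is centred at a kick of scale $s$ which is used at no other step before $m$. If $s<s_0$, then also $|x_j-x_t|<26s$ for some $j\neq t$. Fix $t$, $j$ and the kick, and call the resulting event $\mathcal A$. Fix all parameters except the parameter $\xi$ of this kick.

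Assume first that $j<t$ or $s=s_0$, and fix $x_0$. If $\mathcal A$ holds for one value of $\xi$, then $x_0,\dots,x_t$ are the same for all values. Whenever $\mathcal A$ holds we have $x_m=\Psi(p+\delta s\xi)$. Here $p$ is the position before the kick, and $\Psi$ is the rest of the evolution with this kick deleted. Neither depends on $\xi$, and $\Psi$ preserves measure. The conditional probability of $\mathcal A$ is therefore at most $C(\eps/\delta s)^d$.

If $j>t$, use $x_m$ as the variable of integration and argue backwards. If $\mathcal A$ holds for one $\xi$, then $x_{t+1},\dots,x_m$ are the same for all $\xi$. The point $x_t$ moves by at most $4\delta s$ and still uses the kick. The same bound for the conditional probability follows.

In both cases,
$$\Pp(\mathcal A)\leq C(\eps/\delta s)^d\;\Pp\big(x_t\text{ uses the kick},\ |x_j-x_t|\leq27s\big),$$
where the last condition is omitted if $s=s_0$. By (F1), the sum over the kicks of scale $s$ is at most $C\delta^{-d}(1+\Gamma(m^-))\eps^d$. Summing over $s$, $t$ and $j$ gives (\ref{rec}). \hfill$\Box$

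\subsubsection*{Proof of Lemma \ref{hs}}

Fix $x$ and $h\in[\rho,s_0]$. Freeze the kicks of $\pi$ of scale larger than $h/13$, and those used by the points $g_0^tx$, $0\leq t\leq qn$. Let $O$ be the set of these points, and assume that they are $h$-separated. Put $PF=\E\,F\circ g_0$, where the expectation is over the free parameters. The operators $P$ and $P^*$ are Markov and preserve Lebesgue measure. We first show that, for all cells $B,B'$ and all $t\geq n$,
\begin{equation}\label{heat}
\langle1_B,P^t1_{B'}\rangle\leq Lh^{-d}\rho^{2d}.
\end{equation}
Below, $0\leq F\leq1$ and $\|F\|_1\leq\rho^d$. These conditions are preserved by $P$ and $P^*$.

\emph{Step 1: the energy.} Put
$$\mathcal E(F)=\|F\|_2^2-\|P^*F\|_2^2=\int\operatorname{Var}\big(F(\pi^{-1}z)\big)\,dz.$$
Let $\sigma(y)=\min(h,\operatorname{dist}(y,O))$, $\alpha=\delta/200$ and $Y=\{y\in\Sigma'':\sigma(y)\geq13\rho^3\}$. For $y\in Y$ define
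$$G(y)=\av_{y'\in B(y,3\alpha\sigma(y))}|F(y)-F(y')|^2.$$
Obtain $\pi'$ from $\pi$ by redrawing the free parameters of one layer. A variance dominates an expected conditional variance, so
$$2\mathcal E(F)\geq\E\int|F(y)-F(\pi'^{-1}\pi y)|^2\,dy.$$
For $y\in Y$, let $s$ be the largest scale with $13s\leq\sigma(y)$. By (F1), $y$ is centred at a kick of scale $s$, and this kick is free. If its layer is redrawn, then
$$\pi'^{-1}\pi y=\pi_<^{-1}\big(\pi_<y+\delta s(\xi-\xi')\big),$$
where $\pi_<$ is the composition of the preceding layers. Given $\pi_<$, this point has density at least $c(\delta s)^{-d}$ on $B(y,\delta s/2)\supset B(y,3\alpha\sigma(y))$. Summing over the layers yields
\begin{equation}\label{energy}
\int_YG\leq CK\,\mathcal E(F).
\end{equation}

\emph{Step 2: a Hardy inequality.} Let $Y_2=\{y\in\Sigma'':\sigma(y)\geq h/4\}$. On this set, compare $F$ with its local average. Young's inequality gives
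$$\|F\|_{L^2(Y_2)}^2\leq2\int_YG+C(\delta h)^{-d}\rho^{2d}.$$
Let $Y_1$ be the union of the sets $Y\cap B(o,h/4)$ over the points $o\in O$ within $h/4$ of $\Sigma'$. On each of these sets define $\Theta y=o+(1+\alpha)(y-o)$. The map $\Theta$ sends $Y_1$ injectively into $Y_1\cup Y_2$, with Jacobian $(1+\alpha)^d$. The balls defining $G(y)$ and $G(\Theta y)$ both contain $B(y,2\alpha\sigma(y))$. Hence $|F(y)-F(\Theta y)|^2\leq C(G(y)+G(\Theta y))$, and
$$\|F\|_{L^2(Y_1)}\leq\frac{\|F\|_{L^2(Y_1)}+\|F\|_{L^2(Y_2)}}{1+\alpha}+C\Big(\int_YG\Big)^{1/2}.$$
The set $Y_1\cup Y_2$ covers $\Sigma'$ up to measure $Cn\rho^{3d}$. With (\ref{energy}) we obtain
\begin{equation}\label{hardy}
\int_{\Sigma'}F^2\leq CK^9\mathcal E(F)+Lh^{-d}\rho^{2d}.
\end{equation}

\emph{Step 3: decay.} Put $F_j=P^{*j}F$, and let $(y_j)$ be the chain started from Lebesgue measure. Then $\E|F_{j+1}(y_{j+1})-F_j(y_j)|^2=\mathcal E(F_j)$. One of $y_0,\dots,y_{q-1}$ lies in $\Sigma'$. Therefore, by (\ref{hardy}),
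\begin{equation}\label{nash}
\begin{aligned}
\|F\|_2^2&\leq C\sum_{j<q}\Big(\int_{\Sigma'}F_j^2+\mathcal E(F_j)\Big)\\
&\leq CK^9\big(\|F\|_2^2-\|P^{*q}F\|_2^2\big)+Lh^{-d}\rho^{2d}.
\end{aligned}
\end{equation}
For $F'=P^qF$ we have $2\|F'\|_2^2\leq\|F\|_2^2+\|P^{*q}F'\|_2^2$. Applying (\ref{nash}) to $F'$ gives
$$\|F'\|_2^2\leq CK^9\big(\|F\|_2^2-\|F'\|_2^2\big)+Lh^{-d}\rho^{2d}.$$
Thus $P^q$ and $P^{*q}$ both contract the squared norm by a factor $1-cK^{-9}$, up to the last term. Since $n=K^{11}$, both $\|P^{*t}1_B\|_2^2$ and $\|P^t1_{B'}\|_2^2$ are at most $Lh^{-d}\rho^{2d}$ for $t\geq n/3$. The Cauchy--Schwarz inequality gives (\ref{heat}).

\emph{Step 4: summation.} Let $h(x)$ be the least distance between two of the points $g_0^tx$, $0\leq t\leq qn$. Divide $\Sigma'$ into the classes $Z_h=\{h\leq h(x)<2h\}$ for dyadic $h\in[\rho,s_0)$, the class $Z_{s_0}=\{h(x)\geq s_0\}$, and the class $Z_0=\{h(x)<\rho\}$. By Lemma \ref{returns}, $\E|Z_h|\leq Ah^d$ for $h>0$, and $\E|Z_0|\leq A\rho^d$.

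Accordingly $Q$ is a sum of $CK$ operators $Q_hF=\mathsf M(1_{Z_h}(\mathsf MF)\circ\hat g^{\,n})$, and
$$\|Q_h\|_{\HS}^2\leq L\rho^{-2d}\int_{Z_h}\big|\{y\in Z_h\cap B_x:\ \hat g^{\,n}y\in B_{\hat g^nx}\}\big|\,dx.$$
For $h=0$ the integrand is at most $\rho^d$. For $h>0$, fix $x$ and condition on the frozen parameters. They determine the event $x\in Z_h$ and the point $\hat g^{\,n}x$. The orbit of a point $y\in Z_h$ uses no free kick twice in $qn$ steps, and $\hat g^{\,n}y=g_0^ty$ for some $t\in[n,qn]$. By (F2) and (\ref{heat}), the integrand has conditional expectation at most $Lh^{-d}\rho^{2d}$. In every case $\E\|Q_h\|_{\HS}^2\leq A$. \hfill$\Box$

\subsubsection*{Proof of Lemma \ref{contact}}

By Lemmas \ref{returns} and \ref{hs} and Markov's inequality, with probability tending to one,
\begin{equation}\label{good}
\|Q\|_{\HS}^2\leq A,\qquad\big|\{x:|g_0^tx-x|\leq6r\text{ for some }0<|t|\leq qn\}\big|\leq Ar^d.
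\end{equation}
Fix such a $\pi$. From now on only $\kappa$ is random. Let $S$ be the union of the active balls $C_i$. With probability tending to one, $|S|\leq Kr^{1/2}$.

\emph{Step 1: a short list of profiles.} Fix $\nu\in\Lambda$. Let $\hat U$ be the unitary operator on $L^2(\Sigma')$ induced by $U_0$. That is, $\hat UF(x)=U_0^tF(x)$, where $t$ is the return time of $x$. Put $Q_\nu=\mathsf M\hat U^n\mathsf M$. Its matrix entries are bounded in modulus by those of $Q$. So, on functions constant on cells, $Q_\nu=Q'+Q''$ with $\operatorname{rank}Q'\leq4A$ and $\|Q''\|\leq1/2$.

Let $k=dK$. The operator $Q_\nu^k-Q''^k$ has rank at most $4kA$. For $|F|\leq1$ we have $\|Q''^kF\|_\infty\leq L\rho^{-d/2}2^{-k}\to0$. A ball of radius $2$ in a normed space of dimension $m$ is covered by $C^m$ balls of radius $1/40$. The same applies to the adjoint. Hence there is a list of at most $e^A$ pairs $(F_+,F_-)$, \emph{independent of $\kappa$}, such that for each $|v|\leq1$ some pair satisfies
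\begin{equation}\label{net}
\|\hat U^nQ_\nu^kv-F_+\|_\infty\leq\tfrac1{20},\qquad\|\hat U^{-n}Q_\nu^{*k}v-F_-\|_\infty\leq\tfrac1{20}.
\end{equation}
We put $E_\pm=\{|F_\pm|>1/2\}$.

\emph{Step 2: paths.} The forward path from $x\in\Sigma'$ has $k+1$ legs. Each leg follows $g_0$ until the $n$-th return to $\Sigma'$, and is followed by a jump to a uniform point of the same cell. The backward path is defined with $g_0^{-1}$. A path has at most $L$ points. If $x$ is distributed by Lebesgue measure on $\Sigma'$, so is the point after each jump. Thus the integrated expected number of visits to a set $Y$ is at most $L|Y|$.

Let $p_Y(x)$ be the sum of the probabilities that the two paths meet $Y$ after leaving $x$. Since $\hat U^nQ_\nu^k=(\hat U^n\mathsf M)^{k+1}$, the first function in (\ref{net}) is the expectation of $v$ at the end of the forward path, multiplied by the accumulated phase. The second is the analogous expectation for the backward path. Outside $S$ we have $U_0v=U_1v$. Telescoping along the paths which avoid $S$ gives, on $\Sigma'$,
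\begin{equation}\label{rep}
|U_0v-F_+|,\ |v-F_-|\ \leq\ \tfrac1{20}+2p_S+e_v,\qquad\int_{\Sigma'}e_v\leq L\df_\nu(v).
\end{equation}
Here $e_v(x)$ is the expected sum, along both paths, of the values of $|U_1v-v|$ and of the absolute increments of $v$ at the jumps.

\emph{Step 3: interactions between sites.} Put $p_{ij}=r^{-d}\int_{C_i}p_{C_j}$ and $\gamma=r^{1/10}$. All row and column sums of $(p_{ij})$ are at most $L$. Call a site \emph{bad} if $p_{ii}\geq\gamma$. We claim that at most $A\gamma^{-2}$ sites are bad.

By (\ref{good}), the first legs contribute at most $A$ to $\sum_ip_{ii}$. Let $\tilde C_i$ be the union of the cells meeting $C_i$. The point reached $t$ steps after the $j$-th jump of the forward path contributes to $p_{ii}$ at most
$$r^{-d}\langle1_{\tilde C_i},Q^j(1_{C_i}\circ g_0^t)\rangle\leq Cr^{-d/2}\|Q^*1_{\tilde C_i}\|_2.$$
The sets $\tilde C_i$ form $C$ disjoint families, so the squares of these bounds sum over $i$ to at most $C\|Q\|_{\HS}^2$. There are at most $L$ pairs $(j,t)$, and the backward path is treated in the same way. This proves the claim.

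Call $j\neq i$ a \emph{neighbour} of $i$ if $p_{ij}\geq\gamma$ or $C_i\cap C_j\neq\emptyset$. A site has at most $L/\gamma$ neighbours, and it is a neighbour of at most $L/\gamma$ sites. Let $b_i$ be the sum of the $p_{ij}$ over active $j$ with $p_{ij}<\gamma$. By independence,
$$\E\,e^{b_i/\gamma}\leq\exp(2r^{1/2}L/\gamma)\leq2.$$
There are at most $Cr^{-d}$ sites, and $r^{-d}e^{-K}\to0$. Hence, with probability tending to one,
\begin{equation}\label{light}
b_i\leq K\gamma\quad\text{for every site }i.
\end{equation}

\emph{Step 4: the contact set.} Call a pair on the list \emph{relevant} if, in some core $D$, the proportion occupied by $E_-$ is at least $\eps/2$ and, when $\nu=0$, also at most $1-\eps/2$. Fix a relevant pair. Let $f(x)$ be the proportion of $B(x,\delta r/2)$ occupied by $E_-$. This function is continuous. Call a site \emph{critical} if $\overline B(a_i,r)$ contains a point where $f\geq\eps/4$ and, when $\nu=0$, also $f\leq1-\eps/4$.

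There are at least $cr^{1-d}$ critical sites. Suppose not, and let $D^-$ be $D$ without a boundary layer of width $6r$. The critical balls $\overline B(a_i,r)$ have total volume $o(1)$ and total perimeter at most $Cc$. If $\nu\neq0$, then $f<\eps/4$ on the rest of $D^-$, which contradicts relevance. If $\nu=0$, the rest of $D^-$ is the disjoint union of two open sets, on which $f<\eps/4$ and $f>1-\eps/4$ respectively. Each has proportion at least $\eps/5$, and its boundary in $D^-$ lies on the critical spheres. For small $c$ this contradicts the relative isoperimetric inequality in a cube.

Given the parameters $(\xi,\zeta)$ of a site, call $x\in B(a_i,2r)$ a \emph{discrepancy} if
$$1_{E_+}(x+\delta r\xi)\neq1_{E_-}(x)\quad\text{or}\quad\big|e^{-i\nu r^3\zeta}F_+(x+\delta r\xi)-F_-(x)\big|>\tfrac15.$$
At a critical site, the discrepancies have expected measure at least $c(\delta r)^d$. To see this, let $B$ be the ball of radius $\delta r/2$ about the point which makes the site critical.

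If $\nu=0$, then for each $y\in B$, a proportion at least $\eps/4$ of the points $x\in B$ satisfy $1_{E_-}(x)\neq1_{E_+}(y)$. For $x\in B$, the point $x+\delta r\xi$ has density $c(\delta r)^{-d}$ on $B$. If $\nu\neq0$ and $x\in B\cap E_-$, the second condition can fail only when $\nu r^3\zeta$ lies in an arc of length $2\arcsin(2/5)<1$. This has probability at most $1/2$. The bound follows in both cases.

Consequently the discrepancies have measure at least $c(\delta r)^d$ with probability at least $c\delta^d$. Call a site \emph{successful} if this happens, the site is active and not bad, and none of its neighbours is active. A critical site which is not bad is successful with probability at least $r^{1/2}/L$.

Since $A\gamma^{-2}=o(r^{1-d})$, we can select $r^{1-d}\gamma^2/L$ such sites so that the sets formed by each of them and its neighbours are disjoint. Their successes are independent. As $d\geq2$, the probability that none succeeds is at most $\exp(-r^{-3/10}/L)$. There are at most $r^{-C}e^A$ frequencies and pairs. So, with probability tending to one, every relevant pair has a successful site.

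\emph{Step 5: conclusion.} Let $v$ violate the lemma, and choose $(F_+,F_-)$ by (\ref{net}). By (\ref{rep}), the sets $E_-$ and $\{v\neq0\}\cap\Sigma'$ differ by measure at most $L(|S|+r^{2d})\to0$. So the pair is relevant. Let $i$ be a successful site.

By (\ref{light}), $\int_{C_i}p_S\leq K\gamma r^d$. Hence $p_S$, $e_v$ and $|U_1v-v|$ are all at most $1/100$ on $C_i$, outside a set of measure $CK\gamma r^d+Lr^{2d}$. On $B(a_i,2r)$ only site $i$ acts, and so
$$U_1v(x)=e^{-i\nu r^3\zeta}\,U_0v(x+\delta r\xi).$$
Suppose that neither $x$ nor $x+\delta r\xi$ is exceptional. By (\ref{rep}), both $F_-(x)$ and $e^{-i\nu r^3\zeta}F_+(x+\delta r\xi)$ are within $1/10$ of $v(x)$. Since $|v(x)|\in\{0,1\}$, the point $x$ is not a discrepancy. The discrepancies thus have measure $o((\delta r)^d)$, which contradicts the success of $i$. \hfill$\Box$

\subsubsection*{Proof of Theorem \ref{main}}

By linearity and density, we may assume that $\phi$ is real and $|\phi|\leq1$. Let $D$ be its core, and put $J=\{0\}$ in case (a). Let $T=r^{-8d}$. For a frequency $\lambda$ put
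$$UF=e^{-i\lambda\tau_g}F\circ g=(U_1F)\circ\eta,\qquad Z_\lambda=\Big\|\frac1T\sum_{t<T}U^t\phi\Big\|_2^2\geq\|\Pi_\lambda\phi\|_2^2.$$
Since $\|\tau_g\|_1\leq C$, we have $|Z_\lambda-Z_{\lambda'}|\leq CT|\lambda-\lambda'|$. It is therefore enough to treat a $T^{-2}$-dense set $J'\subset J$ with at most $CT^2$ elements.

Fix $(\pi,\kappa)$. Changing one of the $C\rho^{-d}$ kicks of $\eta$ changes $Z_\lambda$ by at most $CT\rho^d$. By the Efron--Stein inequality, $\operatorname{Var}_\eta Z_\lambda\leq CT^2\rho^d$. Since $T^4\rho^d\to0$, Chebyshev's inequality shows that $\max_{J'}|Z_\lambda-\E_\eta Z_\lambda|\to0$ in probability.

Let $P=\E_\eta U$ and $u=T^{-2}\sum_{t,t'<T}P^{|t-t'|}\phi$. By (F2),
$$|\E_\eta Z_\lambda-\operatorname{Re}\langle u,\phi\rangle|\leq2\beta,$$
where $\beta$ is the measure of the pairs $(x,\eta)$ whose orbit uses a kick of $\eta$ twice in $T$ steps. This number does not depend on $\lambda$. By (F1) and Lemma \ref{returns},
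$$\E\beta\leq T^2\exp(CK^{2/3})\rho^d\to0.$$
It remains to bound $\langle u,\phi\rangle$.

We have $|u|\leq1$ and $|Pu-u|\leq C/T$. Therefore
$$\E_\eta\|U_1u-u\circ\eta^{-1}\|_2^2=2\operatorname{Re}\langle u-Pu,u\rangle\leq C/T.$$
For each $z$, with probability at least $c$, all kicks of $\eta$ near $z$ are off, and $\eta^{-1}z=z$. For $z\in\Sigma'$, with probability at least $c$, only a kick with centre within $\rho$ of $z$ is on, and $\eta^{-1}z$ is uniform in $B(z,\delta\rho)\supset B_z$. These two facts give $\df_\lambda(u)\leq CT^{-1/2}=Cr^{4d}$.

In case (a), put $\nu=0$ and $v_b=1_{\{u>b\}}$ for $|b|\leq1$. In case (b), choose an integer $m$ with $\nu=m\lambda\in[2r^{-3},3r^{-3}]$. Put $v_b=\psi_b(u)$ for $0\leq b\leq1$, where $\psi_b(z)=(z/|z|)^m1_{\{|z|>b\}}$. We have
$$\psi_b(e^{i\theta}z)=e^{im\theta}\psi_b(z),\qquad\int_0^1|\psi_b(z)-\psi_b(z')|\,db\leq(1+2|m|)|z-z'|.$$
In both cases it follows that $\int\df_\nu(v_b)\,db\leq Cr^{4d-3}$. Hence $\df_\nu(v_b)\leq r^{2d}$ outside a set of $b$ of measure $Cr^{2d-3}\to0$.

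Apply Lemma \ref{contact} to the frequencies $\nu$ arising from $J'$, and integrate in $b$. With probability tending to one, and uniformly on $J'$, we obtain
$$\iint_{D\times D}|u(x)-u(y)|\leq C\eps+o(1)\ \text{ in (a)},\qquad\int_D|u|\leq C\eps+o(1)\ \text{ in (b)}.$$
In both cases $|\langle u,\phi\rangle|\leq C\eps+o(1)$. Since $\eps$ is arbitrary, the theorem follows. \hfill$\Box$

\subsubsection*{Proof of Theorem \ref{flows}}

For a continuous function $f$, let $f^\circ$ be $f$ minus its mean on each connected component of the phase space. Let $J$ be $\{0\}$ or one of the sets $\{1/j\leq|\lambda|\leq j\}$. Denote by $W_{f,J}$ the largest mass of an atom in $J$ of the spectral measure of $f^\circ$. The flow is weakly mixing on each component exactly when $W_{f,J}=0$ for all these $J$ and a countable dense set of $f$.

Correlations at a fixed time are continuous in $X$. Hence the spectral measure is weakly continuous in $X$, and $W_{f,J}$ is upper semicontinuous. By Baire's theorem it suffices to make each $W_{f,J}$ arbitrarily small by an arbitrarily small perturbation.

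By Appendix \ref{appB}, we may start from a smooth field $X_0$ whose zeros are hyperbolic. Take the flow boxes $\overline\Sigma\times[0,\ell]$ of Proposition \ref{boxes} in Appendix \ref{appA}, with $d=N-1$.

\emph{Step 1: realizing the perturbation.} Assign to the layers of $\eta$, $\kappa$ and $\pi$ successive subintervals of $(\ell/2,\ell)$ of length $c/K$. For a layer generated by $V(z)$, add the field $\beta(t)V(z)$. Here $\beta\geq0$ is supported in the corresponding subinterval, $\int\beta=1$, and $|\beta^{(j)}|\leq CK^{j+1}$ for $j\leq2$. This realizes the layer with no delay. The added field is divergence-free and has $C^1$ norm at most $CK^2\delta$.

The delay at an active site is produced in an extra subinterval just before its kick. Let $\chi$ be a cutoff supported in $B(a,3r)$ and equal to $1$ on $B(a,5r/2)$. Put $b(z)=\theta\chi(z)(z_1-a_1)$, and use the divergence-free field
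$$(1+\beta\,\partial_1b)\,\partial_t-\beta'b\,\partial_{z_1}.$$
It conserves $z_1+\beta b$, so each orbit leaves the subinterval with the same $z$. On $B(a,2r)$ the delay is
\begin{equation}\label{delay}
\int\big((1+\theta\beta)^{-1}-1\big)\,dt,
\end{equation}
which equals $r^3\zeta$ for a suitable $\theta=O(r^3)$. This perturbation has $C^1$ norm at most $Lr^2$.

We obtain random fields $X_K\to X_0$ in $C^1$. Their return maps and return times to $\Sigma$ are the pairs $(g,\tau_g)$ of Theorem \ref{main}.

\emph{Step 2: $W_{f,J}(X_K)\to0$ in probability.} Every subsequence has a further subsequence along which the limits of Theorem \ref{main} hold almost surely for a countable dense set of $\phi$, and hence for all $\phi$. Fix such a realization.

Let $w_K$ be the projection of $f^\circ$ onto an eigenspace of frequency $\lambda_K\in J$ which realizes $W_{f,J}(X_K)$. The functions $w_K$ are uniformly bounded, since they are limits of time averages. Consider any subsequence with $\lambda_K\to\lambda$ and $w_K\to w$ weakly. The flows converge locally uniformly in time, so $w$ is an eigenfunction of $X_0$ of frequency $\lambda$.

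For $0<t<\ell/2$ we have $w_K(z,t)=e^{i\lambda_Kt}\tilde w_K(z)$, where $\tilde w_K=\Pi_{\lambda_K}\tilde w_K$. Thus
$$|\langle\tilde w_K,\phi\rangle|\leq C\|\Pi_{\lambda_K}\phi\|_2\to0$$
for each $\phi$ allowed in Theorem \ref{main}. Let $O_D$ be the open set of points whose $X_0$-orbit crosses the core $D$. On $O_D$, the function $w$ is zero if $\lambda\neq0$, and constant if $\lambda=0$. Two such constants agree when the corresponding sets overlap. By Proposition \ref{boxes}, $w$ is therefore constant on each component of the phase space. Hence
$$W_{f,J}(X_K)=\langle w_K,f^\circ\rangle\to\langle w,f^\circ\rangle=0.$$
This completes the proof. \hfill$\Box$

\subsubsection*{Proof of Theorem \ref{ham}}

Fix $f\in C(M)$ and $J$ as above. For a regular value $e\in H(M)$, let $W(H,e)$ be the minimum of $1$ and the quantity $W_{f,J}$ for the flow on $H^{-1}(e)$. Put $W=1$ at critical values and $W=0$ outside $H(M)$. Regular levels, their components and their Liouville measures vary continuously with $(H,e)$. So $W$ is upper semicontinuous, and by Fatou's lemma so is $\overline W(H)=\int W(H,e)\,de$. If $\overline W(H)=0$ for all $J$ and a countable dense set of $f$, the conclusion holds for $H$. It is thus enough to make $\overline W$ small near a smooth $H_0$.

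Fix $\eps>0$. By Sard's theorem and Proposition \ref{boxes}, finitely many disjoint compact intervals of regular values cover $H_0(M)$ up to measure $\eps$, and over a neighbourhood of each interval one system of boxes serves all levels. These boxes have symplectic coordinates $(z,t,E)$ with $H_0=E$ and $z\in\Sigma\subset\R^d$, where $d=\dim M-2\geq2$.

We use Hamiltonian kicks. For a layer with Hamiltonian $G(z)$, add $\beta(t)G(z)$ to $H_0$. For a delay, add $\theta\beta(t)\chi(z)E$. Multiply these terms by fixed cutoffs in $E$, equal to $1$ near the respective intervals and with disjoint supports. The resulting Hamiltonian satisfies
$$\|H_K-H_0\|_{C^2}\leq CK^3\delta+Lr\to0.$$

Fix $e$ in one of the intervals. In the boxes, $H_K^{-1}(e)$ is a graph over $(z,t)$, on which $\dot t=\partial_EH_K$. A term $\beta G$ realizes its layer with no delay. A term $\theta\beta\chi E$ produces the delay (\ref{delay}) on $B(a,2r)$. It also moves $z$ by a symplectic map supported in $B(a,3r)$, which is the identity on $B(a,2r)$ and is $O(r)$-close to the identity in $C^1$. The definition of $\kappa$ allows this. So Theorem \ref{main} applies on the level $e$.

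Identify $H_K^{-1}(e)$ with $H_0^{-1}(e)$ through these graphs. The vector fields, the densities of the Liouville measures and the functions $f^\circ$ converge uniformly. Step 2 of the previous proof therefore gives $W(H_K,e)\to0$ in probability. By dominated convergence,
$$\limsup_{K\to\infty}\E\,\overline W(H_K)\leq\eps.$$
Since $\eps$ is arbitrary, Baire's theorem completes the proof. \hfill$\Box$

\appendix
\section{Admissible cross sections}\label{appA}

\begin{proposition}\label{boxes}
Let $X_0$ be a smooth incompressible field with only hyperbolic zeros, on a closed manifold of dimension $d+1\geq3$. There are finitely many disjoint flow boxes, with union $\overline\Sigma\times[0,\ell]$, in which $X_0=\partial_t$ and the volume is $dz\,dt$, such that:
\begin{enumerate}
\item the return map and return time to $\Sigma\times\{0\}$ form an admissible pair;
\item the sets $O_D$ cover a compact set $M_0$ which almost every orbit meets, and whose intersection with each component of the manifold is connected.
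\end{enumerate}
On a regular level of a smooth Hamiltonian, the boxes can be taken in symplectic coordinates $(z,t,E)$, and they then have these properties on all nearby levels.
\end{proposition}

\begin{proof}
Around each zero take a small ball, on whose closure a quadratic form $\mathcal V$ satisfies $X_0\cdot\nabla\mathcal V>0$ away from the zero. Let $M_0$ be the complement of the open balls. By Poincar\'e recurrence, almost every orbit meets $M_0$.

Cover $M_0$ by finitely many flow charts, each with a compact transversal disc, and treat the discs in turn. A short orbit segment meets the previously chosen cubes in finitely many points. So each point of the next disc is the centre of a small cube which can be pushed along the flow, by any time in some interval, to a position disjoint from them. Cover the disc by finitely many cores of such cubes, and push them by distinct times. Finally, thicken all the cubes by a small length $\ell$. This gives property 2. By compactness, every point of $M_0$ crosses an open core within a fixed time $t_0$. The same holds in forward time if the transversals are placed downstream in their charts, as we assume.

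The return map is defined almost everywhere, preserves $dz$, and has integrable return time. A sequence as in Definition \ref{adm} gives a trajectory with jumps of size at most $\eps_0$, separated by times at least $\ell$. If $\eps_0$ is small, such a trajectory still crosses a core within time $t_0+1$ of any visit to $M_0$. If it avoids the cores, it must therefore stay in one of the balls, except during a final interval of length $t_0+1$. In the ball, $\mathcal V$ is nondecreasing between jumps and increases by at least $c$ in each passage through a box. It changes by at most $C\eps_0$ at a jump. For small $\eps_0$ this bounds the number of passages, and proves property 1.

On a regular energy level there are no zeros. We use the charts of the Hamiltonian flow box theorem. Disjointness of the boxes and the crossing of open cores in bounded time persist for nearby energies.
\end{proof}

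\section{Smooth approximation and the zero-average condition}\label{appB}

By a theorem of Zuppa \cite{Zuppa}, smooth divergence-free fields are dense in $\mathfrak X^1(M)$. Divergence-free fields supported in a chart realize any value and any trace-free derivative at a given point. By compactness, one finite dimensional space of sums of such fields does so at all points.

For $N\geq3$, the trace-free matrices with an eigenvalue on the imaginary axis form a semialgebraic set of positive codimension. So the $1$-jets of nonhyperbolic zeros have codimension greater than $N$. By parametric transversality, adding almost any element of our space to a smooth field gives a field with only hyperbolic zeros.

On the flat torus, smoothing can be done by convolution, which preserves the average. A divergence-free field $V$ supported in a chart or a flow box has zero average, because $V_j=\nabla\cdot(x_jV)$ on a lift. All our perturbations therefore preserve the average. Thus Theorem \ref{flows} also holds in the space of periodic $C^1$ incompressible fields of zero average on $\R^N$, $N\geq3$.

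\end{document}
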